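\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}

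\title[Nonzero central values of Hecke $L$-functions of CM fields]{Nonzero central values of Hecke $L$-functions of CM fields as the infinity type varies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a fixed CM field of degree $2g$. There are about $H^g$ critical Hecke characters of $K$ with bounded conductor and infinity type of size at most $H$. We show that only $O(H^\ep)$ of them have a central zero that is not forced by the root number, provided that the Galois action on infinity types is irreducible. This comes within a factor $H^\ep$ of extending Greenberg's finiteness theorem for imaginary quadratic fields to such $K$. For an arbitrary CM field we obtain the bound $O(H^{g/2+\ep})$, and there are fields for which the exponent $g/2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

The $L$-function of a Hecke character is expected to vanish at its central point only rarely, unless its functional equation compels it to. Over an imaginary quadratic field this is known in a very strong form for critical characters of bounded conductor. Over a CM field of higher degree the infinity types fill out a lattice of higher rank, and much less is known. Our aim is to bound the number of central zeros in this lattice.

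Let $K$ be a CM field of degree $2g$, and let $I$ be the set of its embeddings into $\Qbar\subset\C$. A {\em CM type} is a set $\Phi\subset I$ containing exactly one embedding from each conjugate pair. Put
\[
\Lambda=\{n\in\Z^I\colon n_{\bar\sigma}=-n_\sigma\text{ for all }\sigma\}.
\]
This is a lattice of rank $g$, on which $\Gal(\Qbar/\Q)$ acts by $(\tau n)_\sigma=n_{\tau^{-1}\sigma}$. Hecke characters will be unitary and primitive. We say that $\lambda$ has {\em type} $n\in\Lambda$ if
\[
\lambda((\alpha))=\prod_{\sigma\in\Phi}\big(\sigma\alpha/|\sigma\alpha|\big)^{n_\sigma}
\]
whenever $\alpha\equiv1$ modulo the conductor; the product does not depend on $\Phi$.

We call $\lambda$ {\em critical} if every $n_\sigma$ is odd, and we then write $\Phi(\lambda)=\{\sigma\colon n_\sigma>0\}$. The critical characters are the unitary normalizations of the algebraic Hecke characters of odd weight. We call $\lambda$ {\em self-dual} if $\lambda(\bar\fa)=\overline{\lambda(\fa)}$ for all ideals $\fa$, in which case its root number $W(\lambda)$ is $\pm1$. A self-dual character with $W(\lambda)=-1$ has $L(\frac12,\lambda)=0$, and we call such a character {\em forced}.

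Fix an ideal $\fm$. The number of critical characters with conductor dividing $\fm$ and $\max|n_\sigma|\le H$ has order of magnitude $H^g$, if there are any. Let $E(H)$ be the number of these characters that are not forced and yet satisfy $L(\frac12,\lambda)=0$.

\begin{theorem}\label{main theorem}
Suppose that $\Lambda\otimes\Q$ is an irreducible representation of $\Gal(\Qbar/\Q)$. Then for every $\ep>0$,
\[
E(H)\ll H^\ep,
\]
with an implied constant depending only on $K$, $\fm$, and $\ep$.
\end{theorem}

\noindent The hypothesis holds in the generic situation, where the Galois group induces all $2^g$ changes of sign on $\Lambda\cong\Z^\Phi$. It also holds whenever $g$ is prime and $K$ has no imaginary quadratic subfield, and so for every quartic CM field that is not biquadratic. (When $g$ is prime, an element of order $g$ shows that a reducible $\Lambda\otimes\Q$ contains a stable line, and the character of that line cuts out an imaginary quadratic subfield.)

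Theorem~\ref{main theorem} is the case $r_K=0$ of a result that applies to every CM field.

\begin{theorem}\label{general theorem}
Let $r_K$ be the largest integer not exceeding $g/2$ that is the dimension of a Galois-stable subspace of $\Lambda\otimes\Q$. Then for every $\ep>0$,
\[
E(H)\ll_{K,\fm,\ep}H^{r_K+\ep}.
\]
In particular, $E(H)\ll_{K,\fm,\ep}H^{g/2+\ep}$ for every CM field $K$.
\end{theorem}

Some hypothesis is needed in Theorem~\ref{main theorem}. Take $K=\Q(i,\sqrt2)$, for which $r_K=g/2=1$. Let $\varphi_m$ be the Hecke character of $\Q(i)$ attached to the curve $y^2=x^3-m^2x$, and let $\xi((\alpha))=(\alpha/|\alpha|)^8$. Both $\varphi_7$ and $\varphi_{14}$ have root number $-1$ \cite[Chapter II, Section 5]{Ko}, and hence so do $\varphi_7\xi^k$ and $\varphi_{14}\xi^k$ for all $k\ge0$. The critical characters $\lambda_k=(\varphi_7\xi^k)\circ\Nm_{K/\Q(i)}$ have a common conductor $\fm$, and
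\[
L(s,\lambda_k)=L(s,\varphi_7\xi^k)L(s,\varphi_{14}\xi^k).
\]
Thus $W(\lambda_k)=1$ and $L(\frac12,\lambda_k)=0$. Here $E(H)\gg H$, so the exponent $r_K$ is attained.

For $g=1$, Greenberg~\cite{G1,G2} proved that $E(H)$ is bounded. Rohrlich~\cite{Ro} proved the companion theorem in which the type is fixed and one twists by anticyclotomic characters of finite order. Work on fields of higher degree has concentrated on twists of finite order. Hida~\cite{Hi} and Hsieh~\cite{Hs} determined, under suitable hypotheses, the $\mu$-invariant of the anticyclotomic $p$-adic $L$-function of Katz, and so showed that this function of $g$ variables is not identically zero. Burungale, He, Tian, and Ye~\cite{BHTY} obtained nonvanishing for all but finitely many twists with root number $1$ in the tower attached to a single prime of degree one.

Knowing that the $p$-adic $L$-function is nonzero bounds the number of zeros among the types of size at most $H$ by $O(H^{g-1})$, since a $p$-adic analytic hypersurface meets $O(p^{k(g-1)})$ residue classes modulo $p^k$ \cite[Section 3]{Se}. We know of no earlier bound for $E(H)$ that is stronger than this when $g\ge2$. Theorem~\ref{general theorem} lowers the exponent $g-1$ for every CM field with $g\ge2$ except the biquadratic ones, and the example above shows that some such exception is necessary.

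The main difficulty is that an analytic function of several variables can have many integer zeros. For power series with bounded coefficients, we show that nearly all of those zeros are accounted for by linear subspaces. For $v\in\Z^g$ we write $(1+p)^v$ for the vector with entries $(1+p)^{v_i}$; other operations on vectors are also taken entry by entry.

\begin{theorem}\label{series theorem}
Let $p$ be an odd prime, and let $\cO$ be the valuation ring of a complete discretely valued subfield of $\C_p$. Let $F\in\cO[[T_1,\dots,T_g]]$, and put $f(v)=F((1+p)^v-1)$. For every $\ep>0$ and $H\ge2$, the zeros of $f$ in $\Z^g\cap[-H,H]^g$ lie in a union of $O_{F,\ep}(H^\ep)$ affine subspaces of $\Q^g$, on each of which $f$ vanishes at every integer point.
\end{theorem}

\noindent Single points count as affine subspaces. The corresponding question for zeros at $p$-power roots of unity was answered by Monsky~\cite{Mo}; see also Serban~\cite{Sb}.

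Greenberg's theorem suggests that even more is true.

\begin{conj}
Under the hypothesis of Theorem~\ref{main theorem}, the function $E(H)$ is bounded.
\end{conj}

We do not prove this conjecture. Our argument leaves room for a very sparse infinite sequence of zeros lying on a transcendental $p$-adic analytic set. The constants in our theorems are also ineffective.

Section~\ref{strategy} reduces Theorem~\ref{general theorem} to Theorem~\ref{series theorem} and to a proposition stating that the zeros contain no box of large dimension. That proposition rests on a first moment of twisted central values. The sums arising in the moment are estimated in Section~\ref{sums section}, the moment is evaluated in Section~\ref{moment section}, and the proposition is deduced in Section~\ref{box section}. Averaging over anticyclotomic twists, and using Katz's function to pass between twists of infinite and finite order, are ideas of Greenberg and Rohrlich~\cite{G1,G2,Ro}. Sections~\ref{germ section} and~\ref{counting section} contain the proof of Theorem~\ref{series theorem}, which combines an analogue of a theorem of Ax~\cite{Ax} with the determinant method of Bombieri and Pila~\cite{BP}. Pairing these two kinds of input is familiar from the work of Pila and Zannier~\cite{PZ}.

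\section{Subspaces and boxes}
\label{strategy}

Let $h$ be the class number of $K$, let $\tilde K$ be the Galois closure of $K$, and let $w$ be the number of roots of unity in $\tilde K$. Fix a prime $p\nmid 2hw\Nm\fm$ that splits completely in $\tilde K$, and put $N=(p-1)w$. For $v\in\Lambda$ define
\[
\xi_v(\fa)=\prod_{\sigma\in I}(\sigma\alpha)^{Nv_\sigma},\qquad\text{where }\fa^h=(\alpha).
\]
Every conjugate of $\prod_\sigma(\sigma\alpha)^{v_\sigma}$ has modulus $1$, so this number is a root of unity whenever it is a unit. It follows that $\xi_v(\fa)$ does not depend on the choice of $\alpha$, and that
\begin{equation}\label{kernel criterion}
\xi_v(\fa)=1\quad\text{if and only if}\quad\prod_{\sigma\in I}(\sigma\fa)^{v_\sigma}\text{ is the unit ideal of }\tilde K.
\end{equation}
In particular $\xi_v(\fa)=1$ when $\fa=\bar\fa$. The function $\xi_v$ is an unramified Hecke character of type $2hNv$, and $\tau(\xi_v(\fa))=\xi_{\tau v}(\fa)$ for all $\tau\in\Gal(\Qbar/\Q)$.

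Fix an embedding $\iota\colon\Qbar\to\C_p$. For $\fa$ prime to $p$ we have $\iota\xi_u(\fa)\in1+p\Z_p$, so we may define $\ell_u(\fa)\in\Z_p$ by
\[
\iota\xi_u(\fa)=(1+p)^{\ell_u(\fa)}.
\]
For a root of unity $\zeta\in\Qbar$ of order $p^n$, let $\chi_{u,\zeta}$ be the Hecke character of finite order given by $\chi_{u,\zeta}(\fa)=\zeta^{\ell_u(\fa)}$. It is unramified outside $p$. Since $p\nmid hN$, the exponent of its conductor at the prime determined by $\iota\sigma$ equals
\begin{equation}\label{conductor}
n+1-\ord_pu_\sigma\quad\text{if }\ord_pu_\sigma<n,\qquad\text{and}\qquad0\quad\text{otherwise}.
\end{equation}
For a subgroup $\Lambda'\subset\Lambda$, the characters $\chi_{u,\zeta}$ with $u\in\Lambda'$ and $\zeta$ of $p$-power order form a group $X(\Lambda')$.

Now let $\lambda$ be a critical character whose conductor $\ff$ divides $\fm$. Put $\Phi=\Phi(\lambda)$, identify $\Lambda$ with $\Z^\Phi=\Z^g$, and let $\Lambda^+$ be the set of vectors with nonnegative entries. For $\tau\in\Gal(\Qbar/\Q)$ and $\chi=\chi_{\tau u,\zeta}$, set
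\[
[\chi]_\tau=\big((\iota\tau\zeta)^{u_\sigma}\big)_{\sigma\in\Phi}.
\]
By~\eqref{conductor}, $\chi$ is trivial exactly when this vector is trivial. Hence $\chi\mapsto[\chi]_\tau$ is a well-defined homomorphism on $X(\Lambda)$.

\begin{lemma}\label{Katz lemma}
For each $\tau\in\Gal(\Qbar/\Q)$, there are a ring $\cO$ as in Theorem~\ref{series theorem} and a series $F_\tau\in\cO[[T_1,\dots,T_g]]$ such that, for all $v\in\Lambda^+$ and $\chi\in X(\Lambda)$,
\[
F_\tau\big([\chi]_\tau(1+p)^v-1\big)=0\quad\text{if and only if}\quad L(\tfrac12,\lambda\xi_v\chi)=0.
\]
\end{lemma}

\begin{proof}
Let $G$ be the ray class group modulo $\ff p^\infty$. Since $p$ splits completely, every CM type is ordinary for the embedding $\iota\tau$. We use the measure $\mu$ on $G$ constructed by Katz~\cite{Ka} and, for general $\ff$, by Hida and Tilouine~\cite{HT}. It takes values in the valuation ring of a finite extension of the completed maximal unramified extension of $\Q_p$, and it has the following property. Let $\eta$ be a critical character with $\Phi(\eta)=\Phi$ whose conductor has prime-to-$p$ part $\ff$, and let $\hat\eta$ be the character of $G$ with $\hat\eta(\fa)=\iota\tau(\eta(\fa)\Nm\fa^{-1/2})$. Then
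\[
\int_G\hat\eta\,d\mu=0\quad\text{if and only if}\quad L(\tfrac12,\eta)=0.
\]
This is the case $k=1$ of the interpolation formula displayed in the introduction of~\cite{Hs}. The other factors in that formula are nonzero constants, periods, values of the gamma function, Gauss sums, and Euler factors $(1-x)^{\pm1}$ with $|x|\ne1$.

Let $e_\sigma$ be the standard basis of $\Z^\Phi$. Each $\ell_u$ extends to a continuous homomorphism $G\to\Z_p$, and we put
\[
F_\tau(T)=\int_G\hat\lambda\prod_{\sigma\in\Phi}(1+T_\sigma)^{\ell_{\tau e_\sigma}}\,d\mu.
\]
We have $\iota\tau\xi_v=(1+p)^{\ell_{\tau v}}$ and $\iota\tau\chi_{\tau u,\zeta}=(\iota\tau\zeta)^{\ell_{\tau u}}$. At the point in the statement, the integrand is therefore $\hat\eta$ with $\eta=\lambda\xi_v\chi$.
\end{proof}

Theorem~\ref{series theorem}, applied to the single series $F_1$, places the zeros on a small number of subspaces. We use all the series $F_\tau$ together to bound the dimensions of these subspaces.

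\begin{prop}\label{box prop}
There is a positive integer $J$, depending only on $\lambda$ and the choices above, with the following property. Let $z,u_1,\dots,u_e\in\Lambda$, and suppose that the box
\[
S=\{z+k_1u_1+\dots+k_eu_e\colon k_i\in\{0,1,\dots,J\}\}
\]
lies in $\Lambda^+$. If $L(\frac12,\lambda\xi_v)=0$ for all $v\in S$, and $\lambda\xi_z$ is not forced, then the Galois conjugates of $u_1,\dots,u_e$ span a space of dimension at most $g/2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{general theorem}, assuming Theorem~\ref{series theorem} and Proposition~\ref{box prop}]
Each character counted by $E(H)$ can be written as $\lambda\xi_v$, where the type of $\lambda$ has size less than $2hN$ and $v\in\Lambda^+\cap[0,H]^g$. There are finitely many such $\lambda$, so we may fix one. By Lemma~\ref{Katz lemma} and Theorem~\ref{series theorem}, the vectors $v$ to be counted lie in $O(H^\ep)$ affine subspaces $A$, each having the property that $L(\frac12,\lambda\xi_v)=0$ for every $v\in A\cap\Lambda^+$.

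Fix such a subspace $A$ and a residue class of $\Z^g$ modulo $gJ$. Let $P$ be the set of vectors to be counted that lie in both, and suppose that $P$ is nonempty. Choose $z_0,\dots,z_e\in P$ forming an affine basis of the affine span of $P$, and put
\[
u_i=(z_i-z_0)/(gJ)\in\Lambda.
\]
The box with corner $z_0$ and steps $u_1,\dots,u_e$ lies in the convex hull of the $z_i$, and hence in $A\cap\Lambda^+$. By Proposition~\ref{box prop}, the independent vectors $u_i$ lie in a Galois-stable space of dimension at most $g/2$. Therefore $e\le r_K$, and so $\#P\le(H+1)^{r_K}$. Summing over the $(gJ)^g$ residue classes and the $O(H^\ep)$ subspaces completes the proof.
\end{proof}

\section{Sums over ideals subject to congruences}
\label{sums section}

In this section and the next, $\Lambda'\subset\Lambda$ is a Galois-stable subgroup of rank $r>g/2$, and $\lambda$ is any critical character whose conductor $\ff$ is prime to $p$. All ideals denoted by $\fa$, $\fb$, or $\fr$ are prime to $p$. Implied constants may depend on $K$, $p$, $\Lambda'$, and $\lambda$.

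Call an integral ideal {\em reduced} if it is coprime to its conjugate. Every integral ideal is uniquely the product of a reduced ideal and an integral ideal $\fb$ with $\fb=\bar\fb$. Note also that a reduced ideal $\fa$ is determined by $\fa/\bar\fa$.

\begin{lemma}\label{congruence lemma}
Let $\fr$ be a fractional ideal, $k\ge0$ an integer, and $Y\ge1$. The number of reduced ideals $\fa$ with $\Nm\fa\le Y$ such that $\ell_u(\fa)\equiv\ell_u(\fr)\pmod{p^k}$ for all $u\in\Lambda'$ is
\[
\ll Y\big(p^{-k}+Y^{-1/g}\big)^r.
\]
\end{lemma}

\begin{proof}
We may restrict to one ideal class and write $\fa=(\alpha)\fa_0$ with $\fa_0$ fixed. Attach to $\fa$ the point
\[
z(\fa)=(\iota\sigma(\alpha/\bar\alpha))_{\sigma\in\Phi}\in(\Z_p^\times)^g.
\]
Let $j$ be the least integer with $p^j>2Y^{1/g}$. We claim that these points are distinct modulo $p^j$.

Indeed, for distinct reduced ideals $\fa=(\alpha)\fa_0$ and $\fa'=(\alpha')\fa_0$, the number $x=\alpha\bar\alpha'/(\bar\alpha\alpha')$ is different from $1$, and all its conjugates have modulus $1$. Thus $(x-1)\bar\fa\fa'$ is a nonzero integral ideal of norm at most $4^gY^2$. If $z(\fa)\equiv z(\fa')\pmod{p^j}$, then since $\bar x=1/x$, this ideal is divisible by the $j$th power of every prime above $p$. That gives $p^{2gj}\le4^gY^2$, contrary to the choice of $j$.

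Next, we have
\[
\ell_u(\fa)=\ell_u(\fa_0)+\sum_{\sigma\in\Phi}u_\sigma\frac{\log(z_\sigma(\fa)^{hN})}{\log(1+p)}.
\]
As $u$ runs through a basis of $\Lambda'$, the sums on the right define a fixed homomorphism $(\Z_p^\times)^g\to\Z_p^r$ with open image. Put $k'=\min\{k,j-1\}$. The congruences modulo $p^{k'}$ confine $z(\fa)$ to $O(p^{jg-k'r})$ residue classes modulo $p^j$, and the lemma follows.
\end{proof}

Let $\cG$ be the group of fractional ideals $\fa$ such that $\ell_u(\fa)=0$ for all $u\in\Lambda'$. By~\eqref{kernel criterion}, an ideal belongs to $\cG$ if and only if its part above each rational prime does.

\begin{lemma}\label{prime lemma}
Let $q\ne p$ be a rational prime that is unramified in $K$. The prime ideals of norm $q$ lie in distinct nontrivial cosets of $\cG$.
\end{lemma}

\begin{proof}
The Galois group permutes the $2g$ linear forms $u\mapsto u_\sigma$ on $\Lambda'$ transitively. Hence they are all nonzero, and each is repeated the same number $b$ of times. They occur in opposite pairs and span the dual space, so $r\le g/b$. Since $r>g/2$ we have $b=1$; that is, the forms are distinct.

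Fix a prime $\mathfrak P$ of $\tilde K$ above $q$. For a prime $\fp$ of norm $q$ there is exactly one $\sigma$ such that $\mathfrak P$ divides $\sigma\fp$, and different primes $\fp$ give different embeddings $\sigma$. The valuation at $\mathfrak P$ of $\prod_{\sigma'}(\sigma'\fp)^{u_{\sigma'}}$ is $u_\sigma$. The lemma now follows from~\eqref{kernel criterion}.
\end{proof}

The main terms of our first moment involve the series
\[
c(\fr)=\sum_{\substack{\fa\in\fr\cG\\ \fa\text{ reduced}}}\frac{\lambda(\fa)}{\Nm\fa^{1/2}}.
\]
Letting $k\to\infty$ in Lemma~\ref{congruence lemma} shows that this series has $O(Y^{1-r/g})$ terms with $\Nm\fa\le Y$. It therefore converges absolutely.

\begin{lemma}\label{main term lemma}
There is a fractional ideal $\fr_0$ with $c(\fr_0)\ne0$. Moreover, if $\fr$ is fixed and $\fp$ is a prime ideal of sufficiently large prime norm $q$, then
\[
c(\fr\fp)=c(\fr)\big(\lambda(\fp)q^{-1/2}+O(q^{-1})\big).
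\]
\end{lemma}

\begin{proof}
We have an Euler product $c(\fr)=\prod_{q\ne p}c_q(\fr_q)$. Here $\fr_q$ is the part of $\fr$ above $q$, and $c_q$ is the same series restricted to ideals of $q$-power norm. Absolute convergence gives $\sum_q|c_q(1)-1|<\infty$. For the first assertion it is thus enough to show that no $c_q$ is identically zero.

The sum of $c_q$ over all cosets is the sum of $\lambda(\fa)\Nm\fa^{-1/2}$ over all reduced ideals of $q$-power norm. Multiplying it by the corresponding sum over ideals $\fb=\bar\fb$ gives the Euler factor of $L(\frac12,\lambda)$ at $q$, which is nonzero. This proves the first assertion.

The second assertion follows from the Euler product, because Lemma~\ref{prime lemma} gives $c_q(1)=1+O(q^{-1})$ and $c_q(\fp)=\lambda(\fp)q^{-1/2}+O(q^{-1})$.
\end{proof}

\section{Some twist of finite order does not vanish}
\label{moment section}

\begin{prop}\label{moment prop}
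Let $\Lambda'$ and $\lambda$ be as in Section~\ref{sums section}. If $L(\frac12,\lambda\chi)=0$ for every $\chi\in X(\Lambda')$, then $\lambda$ is forced.
\end{prop}

\begin{proof}
Choose $u_0\in\Lambda'$ with no entry equal to zero, and an integer $b$ larger than the $p$-adic valuation of every entry of $u_0$. For $n>b$, let $\zeta$ have order $p^n$. We write $\mathbb E_n$ for the average over the characters $\chi=\chi_{u,\zeta}$, as $u$ runs through $u_0+p^b\Lambda'$ modulo $p^n\Lambda'$. By~\eqref{conductor}, these characters have a common conductor $\fq_n$, which satisfies $\fq_n=\bar\fq_n$ and $\Nm\fq_n\asymp p^{2gn}$.

We begin with the root numbers. Let $\fd$ be the different of $K$. The rule for twisting a local root number by an unramified character \cite[Section 3.2]{Ta} gives
\[
W(\lambda\chi)=W(\lambda)\lambda(\fq_n)\chi(\ff\fd)\prod_{\fp\mid p}W(\chi_\fp).
\]
Here $\chi(\fd)=1$, because $\fd=\bar\fd$. The local components $\chi_\fp$ and $\chi_{\bar\fp}$ are mutually inverse characters of $\Q_p^\times$ of odd order, so $W(\chi_\fp)W(\chi_{\bar\fp})=\chi_\fp(-1)=1$. Therefore
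\begin{equation}\label{root number}
W(\lambda\chi)=W_n\chi(\ff),\qquad\text{where }W_n=W(\lambda)\lambda(\fq_n).
\end{equation}
We let $n$ tend to infinity along a sequence on which $W_n$ converges, say to $W_\infty$. If $\lambda$ is self-dual then $W_\infty=W(\lambda)$, since $\fq_n$ is the product of an ideal and its conjugate.

Let $m$ be the type of $\lambda$, and put
\[
\gamma(s)=\prod_{\sigma\in\Phi}\frac{\Gamma(s+(|m_\sigma|+1)/2)}{\Gamma((|m_\sigma|+1)/2)},\qquad
Q=(2\pi)^{-g}\Nm(\fd\ff\fq_n)^{1/2}\asymp p^{gn}.
\]
The approximate functional equation \cite[Theorem 5.3]{IK} states that
\[
L(\tfrac12,\lambda\chi)=S(\chi)+W(\lambda\chi)\overline{S(\chi)},\qquad
S(\chi)=\frac1{2\pi i}\int_{(2)}L(\tfrac12+s,\lambda\chi)\gamma(s)Q^s\,\frac{ds}s.
\]
Since $\chi(\fb)=1$ whenever $\fb=\bar\fb$, we may write
\begin{equation}\label{reduced sum}
S(\chi)=\sum_{\fa\text{ reduced}}\frac{\lambda(\fa)\chi(\fa)}{\Nm\fa^{1/2}}\,U\Big(\frac{\Nm\fa}Q\Big),\qquad
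U(y)=\frac1{2\pi i}\int_{(2)}D(\tfrac12+s)\gamma(s)y^{-s}\,\frac{ds}s,
\end{equation}
where $D(s)=\sum_{\fb=\bar\fb}\lambda(\fb)\Nm\fb^{-s}$.

Let $K^+$ be the maximal totally real subfield of $K$, and let $\omega$ be the restriction of $\lambda$ to the ideals of $K^+$ that are prime to $p\ff$. Every $m_\sigma$ is odd, so $\omega$ is a ray class character that is odd at every infinite place; in particular it is not principal. We have
\[
D(s)=L(2s,\omega)\prod_{\fp\text{ ramified over }K^+}\big(1+\lambda(\fp)\Nm\fp^{-s}\big).
\]
Thus $D(s)$ is entire and of polynomial growth in vertical strips, and $D_0=D(\frac12)$ is nonzero. Estimating the integral for $U$ on the lines $\Re s=2$ and $\Re s=-\frac12$ gives
\[
U(y)\ll(1+y)^{-2},\qquad U(y)=D_0+O(y^{1/2}).
\]

Now fix a fractional ideal $\fr$, multiply~\eqref{reduced sum} by $\bar\chi(\fr)$, and average. The quantity $\mathbb E_n\,\chi(\fa\fr^{-1})$ vanishes unless $\ell_u(\fa)\equiv\ell_u(\fr)\pmod{p^{n-b}}$ for all $u\in\Lambda'$. By Lemma~\ref{congruence lemma}, the terms with $Y\le\Nm\fa<2Y$ therefore contribute
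\[
\ll Y^{1/2}\big(p^{-n}+Y^{-1/g}\big)^r\big(1+Yp^{-gn}\big)^{-2}\ll Y^{1/2-r/g},
\]
uniformly in $n$. Because $r>g/2$, this bound is summable as $Y$ runs through the powers of $2$, and we may pass to the limit term by term. For fixed $\fa$ and large $n$, the average $\mathbb E_n\,\chi(\fa\fr^{-1})$ is $1$ if $\fa\in\fr\cG$ and $0$ otherwise. Hence $\mathbb E_n\,S(\chi)\bar\chi(\fr)\to D_0c(\fr)$. Using~\eqref{root number} for the dual sum, we obtain the first moment
\[
\mathbb E_n\,L(\tfrac12,\lambda\chi)\bar\chi(\fr)\longrightarrow D_0c(\fr)+W_\infty\overline{D_0c(\ff\fr^{-1})}.
\]

By hypothesis the left-hand side is zero, and so
\begin{equation}\label{cancellation}
D_0c(\fr)=-W_\infty\overline{D_0c(\ff\fr^{-1})}\qquad\text{for every }\fr.
\end{equation}
Take $\fr_0$ as in Lemma~\ref{main term lemma}, and compare~\eqref{cancellation} at $\fr=\fr_0\fp$ and at $\fr=\fr_0$, where $\fp$ has large prime norm $q$. Since $\fp^{-1}\cG=\bar\fp\cG$, that lemma yields
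\[
\lambda(\fp)=\overline{\lambda(\bar\fp)}+O(q^{-1/2}).
\]
The character $\fa\mapsto\lambda(\fa)\lambda(\bar\fa)$ has type $0$, and hence finite order. It therefore equals $1$ at all sufficiently large primes of degree one, so it is trivial. In other words, $\lambda$ is self-dual.

It follows that $D_0$ is real, that $\ff\in\cG$, and that $c(\ff\fr_0^{-1})=c(\bar\fr_0)=\overline{c(\fr_0)}$. Equation~\eqref{cancellation} at $\fr_0$ now says that $W(\lambda)=W_\infty=-1$.
\end{proof}

\section{Boxes of zeros have small dimension}
\label{box section}

We first show that a power series with enough consecutive zeros along a geometric progression vanishes along all of it. The number of zeros required does not depend on the progression.

\begin{lemma}\label{progression lemma}
For every $F\in\cO[[T_1,\dots,T_g]]$ there is a positive integer $J$ with the following property. Let $s,t\in\C_p^g$ satisfy $|s_i-1|<1$ and $|t_i-1|<1$ for all $i$. If $F(st^j-1)=0$ for $0\le j\le J$, then $F(st^j-1)=0$ for all $j\ge0$.
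\end{lemma}

\begin{proof}
The power series ring $\cO[[X,Y]]$ in $2g$ variables is Noetherian. The ideal generated by the series $F((1+X)(1+Y)^j-1)$ with $j\ge0$ is therefore generated by those with $j\le J$, for some $J$. Now substitute $X=s-1$ and $Y=t-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{box prop}]
Let $\tau$ run through a finite set of automorphisms of $\Qbar$ representing $\Gal(\tilde K/\Q)$. Choose $J$ so that Lemma~\ref{progression lemma} holds for each of the series $F_\tau$. Define
\[
Z=\{\chi\in X(\Lambda)\colon L(\tfrac12,\lambda\xi_v\chi)=0\text{ for all }v\in S\},
\]
which contains the trivial character. We claim that $Z$ is stable under multiplication by every character $\chi_{\tau u_i,\zeta}$.

Let $\chi\in Z$ and $v\in S$. Write $v=v_0+ku_i$, where $v_0+ju_i\in S$ for $0\le j\le J$, and put $s=[\chi]_\tau(1+p)^{v_0}$. By Lemma~\ref{Katz lemma}, the one-variable power series
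\[
R(X)=F_\tau\big(s(1+X)^{u_i}-1\big)
\]
vanishes at $X=(1+p)^j-1$ for $0\le j\le J$. By Lemma~\ref{progression lemma}, it does so for all $j\ge0$. The coefficients of $R$ lie in a complete discrete valuation ring, so $R=0$ by the Weierstrass preparation theorem. Evaluating $R$ at $X=(\iota\tau\zeta)(1+p)^k-1$ gives
\[
F_\tau\big([\chi\chi_{\tau u_i,\zeta}]_\tau(1+p)^v-1\big)=0.
\]
A second application of Lemma~\ref{Katz lemma} proves the claim.

Consequently $Z$ contains $X(\Lambda')$, where $\Lambda'$ is the group generated by all the conjugates $\tau u_i$. In particular, $L(\frac12,\lambda\xi_z\chi)=0$ for every $\chi\in X(\Lambda')$. Since $\lambda\xi_z$ is not forced, Proposition~\ref{moment prop} shows that $\Lambda'$ has rank at most $g/2$.
\end{proof}

\section{Algebraic germs of zeros}
\label{germ section}

It remains to prove Theorem~\ref{series theorem}, whose notation we now adopt. We write $\cO\langle x\rangle$ for the ring of power series over $\cO$ whose coefficients tend to $0$. Since $p$ is odd, $(1+p)^{x_i}-1=\exp(x_i\log(1+p))-1$ lies in $p\Z_p\langle x_i\rangle$, and so $f\in\cO\langle x_1,\dots,x_g\rangle$.

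By a {\em variety} we mean a closed subvariety of $\A^g$ that is defined and irreducible over $\Q$. If $z$ is a smooth integer point of a variety $V$, we say that $f$ {\em vanishes on the germ of $V$ at $z$} if the Taylor series of $f$ at $z$ maps to zero in the completed local ring of $V_{\C_p}$ at $z$.

\begin{prop}\label{germ prop}
If $f$ vanishes on the germ of a variety $V$ at a smooth integer point, then $f$ vanishes at every integer point of the affine span of $V$.
\end{prop}

\begin{proof}
After a translation we may take the point to be $0$, and we may assume that $d=\dim V\ge1$. Choose rational linear forms $y=(y_1,\dots,y_d)$ such that $y\colon V\to\A^d$ is finite, of degree $\delta$ say, and is \'etale at $0$. The coordinate ring of $V$ then embeds in $\Q[[y]]$. The coordinates $x_1,\dots,x_g$ become series without constant term that are integral over $\Q[y]$. Put $t_i=\exp(x_i\log(1+p))\in\Q_p[[y]]$.

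Let $\mathfrak o$ be the valuation ring of $\C_p$, and let
\[
\mathfrak N=\{G\in\mathfrak o[[T_1,\dots,T_g]]\colon G(t-1)=0\text{ in }\C_p[[y]]\}.
\]
Our hypothesis is that $F\in\mathfrak N$. The group $\mu_{p^\infty}^g$ acts on $\mathfrak o[[T]]$ by $G^\zeta(T)=G(\zeta(1+T)-1)$. Let $\Gamma$ be the stabilizer of $\mathfrak N$. We will use Kummer theory to show that $\Gamma$ is large.

For $R$ a positive power of $p$, let $A_R$ be the ring of series $\sum c_\alpha y^\alpha\in\C_p[[y]]$ for which $|c_\alpha|R^{|\alpha|}$ is at most $1$ and tends to $0$. This ring is $p$-adically complete. It is also integrally closed, since the Tate algebra $A_R[1/p]$ is factorial and its Gauss norm is multiplicative. Any finitely generated $A_R$-submodule of $\C_p[[y]]$ is $p$-adically complete and separated, and $p$-adic convergence in it implies convergence of each coefficient.

Choose $n$ so that every $p^nx_i$ is integral over $A_R$, and put
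\[
B_0=A_R[p^nx_1,\dots,p^nx_g],\qquad B=B_0[t_1,\dots,t_g].
\]
The ring $B_0$ is finite over $A_R$, and the exponential series shows that $t_i^{p^n}\in1+pB_0$. Hence $B$ is also finite over $A_R$, and $(t_i-1)^{p^n}\in pB$. It follows that for every $G\in\mathfrak o[[T]]$, the series $G(t-1)$ converges $p$-adically in $B$.

Let $E_0\subset E$ be the fraction fields of $B_0\subset B$. Since $E_0$ contains $\C_p$, this is a Kummer extension. Each $\gamma\in\Gal(E/E_0)$ sends $t$ to $\zeta t$ for some $\zeta\in\mu_{p^n}^g$. Thus $\gamma$ preserves $B$ and is $p$-adically continuous on it, so that
\[
\gamma\big(G(t-1)\big)=G^\zeta(t-1)\qquad\text{for all }G\in\mathfrak o[[T]].
\]
In particular, $\zeta\in\Gamma$.

Now suppose that $a\in\Z_p^g$ annihilates $\Gamma$, in the sense that $\prod\zeta_i^{a_i}=1$ for all $\zeta\in\Gamma$. Taking $G=\prod(1+T_i)^{a_i}$, we see that
\[
\theta=\exp\big((a\cdot x)\log(1+p)\big)
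\]
lies in $B$ and is fixed by $\Gal(E/E_0)$. So $\theta\in E_0$, and the degree of $\theta$ over the fraction field of $A_R$ is at most $\delta$. As $\theta$ is integral over $A_R$, its minimal polynomial has coefficients in $A_R$.

This holds for every $R$. As $R$ increases the rings $A_R$ decrease, so the degrees of these minimal polynomials are nondecreasing and bounded. Once the degree is constant, so is the polynomial. Its coefficients then lie in $\bigcap_RA_R=\mathfrak o$. Thus $\theta$ is algebraic over $\C_p$ and hence constant, which means that $a\cdot x=0$. Since the series $x_i$ have rational coefficients, $a$ is a $\Q_p$-linear combination of rational linear forms vanishing on $V$.

Finally, let $u$ be an integer point of the linear span of $V$. We have shown that $a\cdot u=0$ for every $a$ annihilating $\Gamma$. By Pontryagin duality, $(\zeta^{u_1},\dots,\zeta^{u_g})\in\Gamma$ for every $\zeta\in\mu_{p^\infty}$. Applying this element to $F\in\mathfrak N$ and setting $y=0$, we find that $F((1+X)^u-1)\in\cO[[X]]$ vanishes at every $X=\zeta-1$. This series is therefore zero, and its value at $X=p$ is $f(u)$.
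\end{proof}

\section{Integer zeros of power series}
\label{counting section}

When $f$ vanishes on no germ of $V$, the determinant method confines its integer zeros on $V$ to a few hypersurfaces. The $p$-adic form of the method is due to Heath-Brown~\cite{HB}, and the induction on dimension follows Pila and Wilkie~\cite{PW}. Cluckers, Comte, and Loeser~\cite{CCL} have developed this theory for general $p$-adic subanalytic sets. The case we need has a short direct proof, in which uniformity in $V$ comes from a finiteness argument of Denef and van den Dries~\cite{DD}.

\begin{lemma}\label{determinant lemma}
Let $V$ be a variety of dimension $d\ge1$ and degree at most $D$. Suppose that $f$ does not vanish on the germ of $V$ at any smooth integer point. Then for $\ep>0$ and $H\ge2$, the integer zeros of $f$ in $V\cap[-H,H]^g$ lie on $O(H^\ep)$ rational hypersurfaces of degree $O(1)$, none of which contains $V$. The implied constants depend only on $F$, $D$, and $\ep$.
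\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $F$, $D$, and $\ep$. We may assume that $V$ has an integer point. We use the substitution from Noether normalization: if a nonconstant polynomial in $y_1,\dots,y_j$ over a field has degree less than $e$, then replacing $y_i$ by $y_i+y_j^{e^i}$ for all $i<j$ makes it a constant multiple of a polynomial that is monic in $y_j$. This change of variables is invertible over $\Z$.

We first choose coordinates. Start with $y=x$, and treat $j=g,g-1,\dots,d+1$ in turn. The functions $y_1,\dots,y_j$ are algebraically dependent on $V$, so by B\'ezout's theorem they satisfy a primitive integer polynomial $P_j$ of bounded degree. The reduction of $P_j$ modulo $p$ is nonconstant, because $V$ has an integer point. After a substitution as above and multiplication by a $p$-adic unit, we have
\begin{equation}\label{distinguished}
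P_j=y_j^{\delta_j}+\sum_{i<\delta_j}P_{ji}(y_1,\dots,y_{j-1})y_j^i+pP_j^*(y_1,\dots,y_j),
\end{equation}
where $\delta_j\ge1$, all degrees are bounded, and the coefficients are $p$-integral rational numbers. Later substitutions preserve this shape. Only boundedly many coordinate systems and lists of degrees can arise, so we may regard them as fixed.

The coefficient of $y_j^{\delta_j}$ in $P_j$ is nonzero at an integer point of $V$. Hence each $y_j$ with $j>d$ is algebraic over its predecessors in $\Q(V)$, and so $y_1,\dots,y_d$ are algebraically independent on $V$. For $j>d$, let $R_j(y_1,\dots,y_d,y_j)$ be the irreducible relation satisfied on $V$. The equation $\prod_j\partial R_j/\partial y_j=0$ defines a hypersurface of bounded degree not containing $V$, and we discard the points lying on it. At every remaining point, $V$ is smooth and $y_1,\dots,y_d$ are local coordinates.

Next we eliminate $y_{d+1},\dots,y_g$. Regard the coefficients of the $P_{ji}$ and $P_j^*$ in~\eqref{distinguished} as a vector $a$ of indeterminates, whose value for $V$ is $a_V$. By Weierstrass division, the ring
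\[
\cO\langle a,y_1,\dots,y_g\rangle/(P_{d+1},\dots,P_g)
\]
is free of finite rank over $\cO\langle a,y_1,\dots,y_d\rangle$. Let $\sum_iC_i(a,y_1,\dots,y_d)X^i$ be the characteristic polynomial of multiplication by $f$. Let $i_0$ be the least index for which $C=C_{i_0}(a_V,y_1,\dots,y_d)$ is a nonzero series.

We claim that $C$ vanishes at every remaining integer zero $z$ of $f$ on $V$. The image $\phi$ of $f$ in the completed local ring of $V_{\C_p}$ at $z$ is nonzero by hypothesis, and that ring is a domain. The Cayley--Hamilton theorem therefore gives
\[
\sum_{i\ge i_0}C_i(a_V,y_1,\dots,y_d)\phi^{i-i_0}=0.
\]
Evaluating at $z$, where $\phi$ vanishes, proves the claim.

To control $C$ uniformly in $V$, write $C_{i_0}=\sum_\alpha c_\alpha(a)y^\alpha$. Let $\mathfrak c$ be the ideal of the Noetherian ring $\cO\langle a\rangle$ generated by the $c_\alpha$. Since $c_\alpha\to0$, the Artin--Rees lemma shows that $c_\alpha\in p\mathfrak c$ once $|\alpha|$ is large. Only boundedly many series $C_{i_0}$ occur, so the coefficients of $C$ of largest absolute value all have bounded degree. Divide $C$ by one of them. Its reduction is then a nonzero polynomial of bounded degree, which we may assume to be nonconstant, as otherwise $C$ has no zeros. One more substitution in $y_1,\dots,y_d$ makes the reduction monic in $y_d$, up to a constant, of bounded degree $\delta$. By Weierstrass division, every element of $\cO\langle y_1,\dots,y_d\rangle$ is congruent modulo $C$ to one of the form
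\begin{equation}\label{division}
\sum_{i<\delta}y_d^ih_i(y'),\qquad\text{where }y'=(y_1,\dots,y_{d-1})\text{ and }h_i\in\cO\langle y'\rangle.
\end{equation}

We can now apply the determinant method. At the points being counted, the $y_i$ are integers of size at most $H^b$, where $b$ is bounded. Choose integers
\[
A>2gd(b+1)/\ep,\qquad M\ge2\delta A^{d-1},\qquad n=M^d,
\]
and let $p^k$ be the least power of $p$ that is at least $H^{\ep/g}$. Sort the points into $O(H^\ep)$ classes according to the value of $y'$ modulo $p^k$.

Take any $n$ points of one class, say with $y'\equiv w'\pmod{p^k}$. Let $\Delta$ be the determinant of the values at these points of the $n$ monomials in $y_1,\dots,y_d$ of degree less than $M$ in each variable. Then $\Delta$ is an integer, and
\[
|\Delta|\le n!\,H^{bdMn}\le H^{(b+1)dMn}.
\]
On the other hand, write each monomial in the form~\eqref{division} and expand the $h_i$ about $w'$. By multilinearity, $\Delta$ is a convergent $\cO$-linear combination of determinants formed from $n$ distinct functions $y_d^i(y'-w')^\beta$ with $i<\delta$. At most $\delta(AM)^{d-1}\le n/2$ of the pairs $(i,\beta)$ have $|\beta|<AM$. Hence $\ord_p\Delta\ge kAMn/2$. Since
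\[
p^{kAMn/2}\ge H^{\ep AMn/(2g)}>H^{(b+1)dMn},
\]
we conclude that $\Delta=0$.

The matrix of values of these monomials on the whole class thus has rank less than $n$. So a nonzero rational polynomial in $y_1,\dots,y_d$ of bounded degree vanishes on the class. It does not vanish on $V$, because $y_1,\dots,y_d$ are algebraically independent there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{series theorem}]
Call an affine subspace of $\Q^g$ {\em good} if $f$ vanishes at all of its integer points. We prove by induction on $d$ that, for every variety $V$ of dimension $d$ and degree at most $D$, the integer zeros of $f$ in $V\cap[-H,H]^g$ lie in $O_{F,D,\ep}(H^\ep)$ good subspaces. The theorem is the case $V=\A^g$.

When $d=0$ there is at most one such zero, and it is itself a good subspace. Let $d\ge1$. If $f$ vanishes on the germ of $V$ at a smooth integer point, then the affine span of $V$ is good by Proposition~\ref{germ prop}. Otherwise Lemma~\ref{determinant lemma} places the zeros on $O(H^{\ep/2})$ hypersurfaces of bounded degree. By B\'ezout's theorem, each of these meets $V$ in boundedly many varieties of dimension $d-1$ and bounded degree. Applying the induction hypothesis to them, with $\ep/2$ in place of $\ep$, completes the proof.
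\end{proof}

Together with Proposition~\ref{box prop} and the reduction in Section~\ref{strategy}, this establishes Theorems~\ref{main theorem} and~\ref{general theorem}.

\end{document}
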